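\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Edges and cusps of polynomials in free random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using functional equations of subordination type, we show that the density
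of a self-adjoint polynomial $P$ of any degree in free variables with
regular laws has no singularities other than square-root edges and
cubic-root cusps, unless $P$ is affine in one variable or $\lambda-P$
factors at the point $\lambda$ in question.
\end{abstract}

\maketitle

\section{Introduction}

The density of a sum of two free random variables has been studied in
detail over the last three decades. Under mild assumptions on the summands
it vanishes like a square root at an edge of its support and like a cubic
root at an inner zero. See Biane \cite{Bi97}, Bao, Erd\H os and Schnelli
\cite{BES}, Moreillon and Schnelli \cite{MoS}, Moreillon \cite{Mo} and, for
products, Ji \cite{Ji}. In random matrix theory these two shapes go with
the Tracy--Widom and Pearcey statistics.

Much less is known for other polynomials. Belinschi, Mai and Speicher
\cite{BMS} showed how to compute their laws. Arizmendi, C\'ebron, Speicher
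and Yin \cite{ACSY} determined the atoms and described the smoothness of
densities as out of reach. For semicircular variables and Haar unitaries
the Cauchy transform is algebraic (Shlyakhtenko and Skoufranis \cite{SS}),
but this does not tell which exponents occur. Fronk, Kr\"uger and Nemish
\cite{FKN} proved that \emph{quadratic} polynomials in semicircular
variables have square-root edges, apart from certain reducible cases. To
our knowledge the corresponding problem has remained open in every higher
degree, even for semicircular variables.

We solve it for all degrees, for inner points as well as edges, and for a
large class of laws. The method comes from Chistyakov and G\"otze
\cite{CG}. They define free convolution by a system of functional equations
for the subordination functions of Voiculescu \cite{Vo93} and Biane
\cite{Bi98}. They then obtain limit theorems from a priori bounds,
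uniqueness of the solution and perturbation of the equations. We write
their system as a statement about subspaces, in which form it applies to
every polynomial. We solve it on the real axis and perturb the solution.
Uniqueness then excludes branch points of order greater than three.

Section~2 states the results and compares them with earlier work.
Section~3 collects auxiliary facts. Section~4 introduces the subordination
equations, and Section~5 solves them at a real point. The results of
Section~2 are proved in Section~6.

\section{Results}

Let $M$ be a von Neumann algebra with a faithful normal tracial state
$\tau$, generated by $*$-free elements $x_1,\dots,x_n$. Each $x_j$ is
self-adjoint or unitary. Let $\mu_j$ be its law and $K_j=\supp\mu_j$.
Throughout the paper we assume that $\mu_j$ has no atoms and that
\begin{equation}\label{reg}
\int\frac{\mu_j(dt)}{|t-s|^2}=\infty\qquad\text{for every }s\in K_j .
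\end{equation}
Condition \eqref{reg} holds if discs of small radius $a$ centred in $K_j$
have mass at least $ca^2$. Examples are the semicircle, arcsine and
atomless Marchenko--Pastur laws, Haar measure on the circle, and laws of
Jacobi type on several intervals with exponents in $(-1,1]$.

Put $\cA_j=\C[X_j]$ with $X_j^*=X_j$ if $x_j$ is self-adjoint, and
$\cA_j=\C[X_j,X_j^{-1}]$ with $X_j^*=X_j^{-1}$ if $x_j$ is unitary. Let
$\cA$ be the free product of the $\cA_j$. In the two extreme cases $\cA$ is
the algebra of noncommutative polynomials or the group algebra of a free
group. Fix $P=P^*\in M_r(\cA)$. Let $\mu$ be the law of $P(x)$ with respect
to $r^{-1}\Tr\otimes\tau$, and let
$$
G_\mu(z)=\int\frac{\mu(du)}{z-u},\qquad z\in\C^+ .
$$

A $k\times k$ matrix over $\cA$ is \emph{full} if it is not a product of a
$k\times(k-1)$ and a $(k-1)\times k$ matrix. It is \emph{irreducible} if it
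is full, is not invertible over $\cA$, and is not a product of two
non-invertible square matrices. For $k=1$, full means nonzero, and
irreducible has its usual meaning. Square matrices $A,B$ are \emph{stably
associated} if $A\oplus1=U(B\oplus1)U'$, with identity blocks of suitable
sizes and with $U,U'$ invertible over $\cA$.

We call a real number $\lambda$ \emph{ordinary} if
$\lambda-P=P_1\cdots P_k$ with irreducible $P_i$, where
\begin{enumerate}
\item exactly one of the operators $P_i(x)$ has no bounded inverse, and
\item this $P_i$ is not stably associated to any $X_j-t$ with $t\in K_j$.
\end{enumerate}
Ordinary points belong to $\supp\mu$. Our main result is the following.

\begin{theorem}\label{main}
Let $\lambda$ be ordinary. Near $\lambda$ the function $G_\mu$ is a
convergent power series in $(z-\lambda)^{1/k}$ with $k\in\{1,2,3\}$, and
$\mu$ has a continuous density $p$ of one of three types.
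\begin{enumerate}
\item[(a)] $k=1$, and $p$ is real-analytic and positive.
\item[(b)] $k=2$, and $p(u)=f(u)\sqrt{(\pm(u-\lambda))_+}$ for one choice
of the sign, where $f$ is real-analytic and positive.
\item[(c)] $k=3$, and $p(u)=c|u-\lambda|^{1/3}+O(|u-\lambda|^{2/3})$ with
$c>0$.
\end{enumerate}
\end{theorem}

Alt, Erd\H os and Kr\"uger \cite{AEK}, following Ajanki, Erd\H os and
Kr\"uger \cite{AjEK}, obtained this classification for operator-valued
semicircular elements with a flat covariance. Linearizations of polynomials
are not flat, and the local laws of Erd\H os, Kr\"uger and Nemish
\cite{EKN} for general polynomials assume boundedness and stability of the
solution. In Theorem~\ref{main} flatness is replaced by a condition which
can often be checked by algebra alone.

\begin{proposition}\label{crit}
Let $r=1$. Suppose that all $x_j$ are unitary, or that all $x_j$ are
self-adjoint and $P$ is not of the form $aX_j+b$. Then every
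$\lambda\in\supp\mu$ for which $\lambda-P$ is irreducible is ordinary.
\end{proposition}

By a theorem of Vol\v ci\v c \cite{Vol}, a noncommutative polynomial $P$
has only finitely many values $\lambda$ with $\lambda-P$ reducible, unless
$P=f(Q)$ for a one-variable polynomial $f$ of degree at least two. For most
polynomials there is no such value.

\begin{corollary}\label{generic}
Let $r=1$ and let all $x_j$ be self-adjoint. Suppose that $\deg P\ge2$ and
that the homogeneous part of $P$ of highest degree is irreducible. Then
$\supp\mu$ is a finite union of intervals, and $\mu$ has a density which is
H\"older continuous with exponent $1/3$. The density vanishes like a square
root at every endpoint. It has finitely many zeros inside the support, all
of them cubic-root cusps, and is real-analytic where it is positive.

For $n\ge2$ and each degree $D\ge2$, the hypothesis holds outside a proper
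real algebraic subset of the self-adjoint polynomials of degree at most $D$.
\end{corollary}

For $D=2$ and semicircular variables, the square-root edges are due to
\cite{FKN}.

\begin{corollary}\label{moments}
Let $\lambda=\max\supp\mu$ be ordinary and let $\min\supp\mu>-\lambda$.
Then there is $c>0$ such that $\int u^k\mu(du)\sim c\lambda^kk^{-3/2}$ as
$k\to\infty$.
\end{corollary}

For finitely supported random walks on free groups, asymptotics of this
form are the local limit theorem of Lalley \cite{La}, whose proof uses the
positivity of the weights. Corollary~\ref{moments} allows signed, complex
and matrix weights.

\begin{remark}
Assumptions of the kind we make are needed. For semicircular $x_1,x_2$, the
reducible polynomial $(X_1+iX_2)(X_1-iX_2)$ has a density of order
$u^{-1/2}$ at $0$. The polynomial $X_1$ reproduces $\mu_1$. Without
\eqref{reg}, even $X_1+X_2$ can have other edge exponents (Lee and Schnelli
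\cite{LS}). Case (c) occurs at $\lambda=0$ for $X_1+X_2$ when $x_1$ is
uniform on $[-2,-1]\cup[1,2]$ and $x_2$ is a centred semicircular element
of variance $2$. We do not classify the singularities at points which are
not ordinary.
\end{remark}

\section{Auxiliary results}

We start with two known results. The ring $\cA$ is a free ideal ring, being
a free product of principal ideal domains over a field
\cite[Section~5.3]{Co95}. Hence Cohn's unique factorization theorem
\cite[Section~3.2]{Co06} applies.

\begin{proposition}\label{cohn}
Fullness of square matrices over $\cA$ is preserved by products and by
stable association. Every full non-invertible matrix is a product of
irreducible ones. Up to order and stable association, the factors depend
only on the stable association class of the matrix.
\end{proposition}

The next statement is the Perron--Frobenius theorem of Evans and
H\o egh-Krohn \cite{EH}.

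\begin{proposition}\label{PF}
Let $\cG$ be a positive linear map of a finite-dimensional $C^*$-algebra.
Its spectral radius is an eigenvalue of $\cG$ and of the adjoint map, with
positive semidefinite eigenvectors. Suppose that no projection $q\ne0,1$
satisfies $\cG(q)\le cq$ for some $c$. Then these eigenvectors are positive
definite and the eigenvalue is algebraically simple.
\end{proposition}

Put $\cH=L^2(M,\tau)$. Since $M$ is finite, a matrix in $M_d(M)$ which is
bounded below or surjective on $\C^d\otimes\cH$ is invertible. In
particular, a product of square matrices is invertible only if all factors
are. For a smooth family of invertible matrices we have \cite{FK}
\begin{equation}\label{FK}
\frac d{ds}(\Tr\otimes\tau)\log|T_s|
=\Re(\Tr\otimes\tau)\Big(\frac{dT_s}{ds}T_s^{-1}\Big).
\end{equation}

\begin{lemma}\label{lin1}
For $t\in K_j$ the element $X_j-t$ is irreducible.
\end{lemma}

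\begin{proof}
Choose a character $\chi$ of $\cA$ with $\chi(X_j)=t$. It vanishes on
$X_j-t$, which is therefore not a unit. Let $\partial$ be the Fox
derivative defined by $\partial X_i=\delta_{ij}$ and
$\partial(ab)=(\partial a)b+\chi(a)\partial b$. If $X_j-t=ab$ and
$\chi(a)=0$, then $1=(\partial a)b$, so $b$ is a unit. The case $\chi(b)=0$
is symmetric.
\end{proof}

We use Anderson's self-adjoint linearization \cite{An}.

\begin{lemma}\label{lin}
There are $l\ge r$, $b=b^*\in M_l(\C)$ and $a_j=a_j^*\in M_l(\cA_j)$ with
the following property. Put $b(z)=b+(z1_r\oplus0)$ and
$L(z)=b(z)-\sum_ja_j$. Then $L(z)$ is stably associated to $z-P$. For
non-real $z$, the upper left $r\times r$ block of $L(z)(x)^{-1}$ is
$(z-P(x))^{-1}$.
\end{lemma}

\begin{proof}
A monomial is a corner entry of the inverse of a unipotent bidiagonal
matrix whose entries lie in the algebras $\cA_j$. Taking direct sums, we
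write $P/2=\alpha U^{-1}\beta$ with $U$ of this type and with scalar
matrices $\alpha,\beta$. The matrix
$$
L(z)=\begin{pmatrix}z&\alpha&\beta^*\\ \alpha^*&0&U^*\\ \beta&U&0
\end{pmatrix}
$$
has an invertible lower right block with Schur complement $z-P$.
\end{proof}

Let $M_j$ be the von Neumann algebra generated by $x_j$, and put $M_0=\C$.
Let $E_j$ be the conditional expectation onto $M_j$, and $E=E_0$. The space
$\cH$ is the orthogonal sum of $\C$ and the spaces of reduced words in
centred elements of $M_1,\dots,M_n$. Let $\Pi_j$ be the projection onto the
words whose last letter is in $M_j$, and put $\Pi_0=0$. These maps act on
matrices entrywise.

\begin{lemma}\label{fock}
Let $T\in M_d(M)$ be invertible and $R=T^{-1}$. Let
$\iota_0,\dots,\iota_n\in M_d(\C)$ be complementary idempotents with
$T\iota_j\in M_d(M_j)$. Put $q_j=E(T\iota_jR)$. Then
\begin{equation}\label{fockid}
Rq_j=\Pi_j(R)+\iota_jE(R),\qquad j=0,\dots,n .
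\end{equation}
\end{lemma}

\begin{proof}
Regard $E$ as the projection of $\cH$ onto $\C$. Left multiplication by
$M_i$ commutes with $\Pi_j$ for $i\ne j$, and with $\Pi_j+E$ for $i=j$.
Hence, as operators on $\C^d\otimes\cH$,
$$
\Pi_jT+ET\iota_j=T\Pi_j+T\iota_jE .
$$
Multiply by $R$ on both sides and apply the result to $\C^d\otimes1$.
\end{proof}

\section{The subordination equations}

This section puts the equations of \cite{CG} in geometric form and proves
existence and uniqueness away from the spectrum.

A \emph{graded} space is a finite-dimensional complex space
$W=W_1\oplus\dots\oplus W_n$. A subspace is graded if it is the sum of its
intersections with the $W_j$. A linear map is graded if it respects the
summands, and a sesquilinear form is graded if it makes them orthogonal.
Let $t=(t_1,\dots,t_n)\in K=\prod_jK_j$ have the law $\bigotimes_j\mu_j$.
Let $\ve$ act on $W_j$ as $\ve_j$, where $\ve_1,\dots,\ve_n$ are
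independent symmetric signs, independent of $t$. The symbol $\E$ denotes
expectation over $(t,\ve)$.

A \emph{system} $(W,\Lambda,\Gamma)$ consists of a graded space $W$, an
arbitrary subspace $\Gamma$, and subspaces
$$
\Lambda(t)=\bigoplus_{j=1}^n\ran T_j(t_j),\qquad
\dim\Lambda(t)+\dim\Gamma=\dim W .
$$
Here $T_j$ is a matrix over $\cA_j$ whose columns take values in $W_j$, and
$T_j(t_j)$ is injective for all $t_j\in K_j$. Let the columns of $T_0$ be a
basis of $\Gamma$. We call $T=(T_0,T_1,\dots,T_n)$ a matrix of the system.
The system is \emph{invertible} if $T(x)$ is invertible. Equivalently,
$\Gamma\otimes\cH$ and the closed subspace
$\Lambda(x)=\bigoplus_j\ran T_j(x_j)$ are complementary in $W\otimes\cH$.

Let $N$ be a graded subspace. The $\cA_j$ are principal ideal domains. So
invertible column operations bring each $T_j$, including $T_0$, to the form
$(T_j',T_j'')$, where $T_j'$ takes values in $N$ and the columns of $T_j''$
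are linearly independent modulo $N$. In a suitable basis and order,
\begin{equation}\label{tri}
T=\begin{pmatrix}T'&*\\0&T''\end{pmatrix}
=\begin{pmatrix}1&0\\0&T''\end{pmatrix}
\begin{pmatrix}1&*\\0&1\end{pmatrix}
\begin{pmatrix}T'&0\\0&1\end{pmatrix}.
\end{equation}
The matrix $T_j''(t_j)$ is injective modulo $N$ for all but finitely many
$t_j$. As the $\mu_j$ have no atoms, the integer
\begin{equation}\label{delta}
\dim(N\cap\Lambda(t))+\dim(N\cap\Gamma)-\dim N
\end{equation}
is almost surely equal to a constant $\delta(N)$. The block $T'$ has
$\dim N$ rows and $\dim N+\delta(N)$ columns.

We call $N$ a \emph{subsystem} if \eqref{delta} vanishes for \emph{all}
$t\in K$. Then $N$ and $W/N$ are systems with matrices $T'$ and $T''$. By
\eqref{tri}, $W$ is invertible if and only if both of them are.

A pair $(V,\Omega)$ of graded subspaces is \emph{admissible} if
$$
W=V\oplus\Omega=\Lambda(t)\oplus\Omega=V\oplus\Gamma
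\qquad\text{for all }t\in K .
$$
A linear map is \emph{odd} if it sends $V$ into $\Omega$ and $\Omega$ into
$V$. A form is \emph{even} if it makes $V$ and $\Omega$ orthogonal. There
is a unique odd map $S=S(t,\ve)$ with
$$
(1+S)V=\Lambda(t),\qquad(1+S)\Omega=\ve\Gamma .
$$
On $V$ it is graded, continuous in $t$ and independent of $\ve$. On
$\Omega$ it has the form $\ve S^0\ve$ with a constant map $S^0$. We call
the pair a \emph{solution} if
\begin{equation}\label{sub}
\E S=0 .
\end{equation}

\begin{remark}
Take $W_1=W_2=\C^2$, let $\ran T_j(t_j)$ be the line of slope $t_j$, and
let $\Gamma=\{((v,w_1),(v,w_2)):w_1+w_2=zv\}$. Let $\Omega\cap W_j$ have
slope $Z_j$, and put $F_j=1/G_{\mu_j}$. On $V$, equation \eqref{sub} says
that $V\cap W_j$ has slope $Z_j-F_j(Z_j)$. On $\Omega$ it then says that
$$
z=Z_1+Z_2-F_1(Z_1)=Z_1+Z_2-F_2(Z_2).
$$
These are the equations (2.3) of \cite{CG}.
\end{remark}

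Let $Y$ be odd and graded, with $1+Y$ and all $1-SY$ invertible. Put
\begin{equation}\label{chart}
S_Y=(1-SY)^{-1}(S-Y).
\end{equation}
Then $(1+Y)(1+S_Y)=(1+S)(1+YS_Y)$. Hence $((1+Y)V,(1+Y)\Omega)$ is
admissible, and it is a solution if and only if $\E S_Y=0$. All graded
pairs near $(V,\Omega)$ arise in this way from small $Y$.

With a solution we associate two linear maps, acting on even graded forms
$\varphi$ and on odd graded maps $Y$:
$$
(\cG\varphi)(\xi,\xi')=\E\varphi(S\xi,S\xi'),\qquad\cB Y=\E(SYS).
$$
The derivative of $Y\mapsto\E S_Y$ at $0$ is $\cB-1$. After the choice of
an even graded inner product, $\cG$ is a positive map of a $C^*$-algebra of
block diagonal matrices. Its spectral radius is
$$
\varrho=\lim_{k\to\infty}\big(\E\|S^{(k)}\cdots S^{(1)}\|^2\big)^{1/k},
$$
where the $S^{(i)}$ are independent copies of $S$. We call $\varrho$ the
\emph{radius} of the solution. Let $S,S'$ belong to solutions of two
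systems, with the same $(t,\ve)$. The Cauchy--Schwarz inequality shows that
\begin{equation}\label{CS}
\begin{gathered}
Y\mapsto\E(SYS')\quad\text{and}\quad
\varphi\mapsto\E\varphi(S\,\cdot,S'\,\cdot)\\
\text{have spectral radius at most }\sqrt{\varrho\varrho'} .
\end{gathered}
\end{equation}

A graded subspace $N$ is \emph{invariant} if
$N=(N\cap V)\oplus(N\cap\Omega)$ and $SN\subset N$ almost surely, hence for
all $(t,\ve)$. In this case
\begin{equation}\label{inv}
N\cap\Lambda(t)=(1+S)(N\cap V),\qquad N\cap\Gamma=(1+S^0)(N\cap\Omega).
\end{equation}
Thus $N$ is a subsystem, and we obtain solutions of $N$ and $W/N$. A chain
of invariant subspaces makes $\cG$ and $\cB$ block triangular. The diagonal
blocks correspond to ordered pairs of successive quotients, and they obey
\eqref{CS}. In particular, $\varrho$ is the largest of the radii of these
quotients.

\begin{lemma}\label{uniq}
Let two systems have solutions with $\varrho\varrho'<1$. Let $A:W'\to W$ be
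a graded map with $A\Lambda'(t)\subset\Lambda(t)$ and
$A\Gamma'\subset\Gamma$. Then $AV'\subset V$, $A\Omega'\subset\Omega$ and
$AS'=SA$. In particular, two solutions of one system with
$\varrho\varrho'<1$ coincide.
\end{lemma}

\begin{proof}
Write $A=D+Y$, where $D$ sends $V',\Omega'$ into $V,\Omega$, and $Y$ sends
them into $\Omega,V$. The assumption on $A$ reads $Y+DS'=S(D+YS')$. Taking
expectations gives $Y=\E(SYS')$. So $Y=0$ by \eqref{CS}.
\end{proof}

\begin{lemma}\label{lift}
Let $N$ be a subsystem. Solutions of $N$ and $W/N$ whose radii have product
less than $1$ are induced by a solution of $W$ for which $N$ is invariant.
\end{lemma}

\begin{proof}
Identify $W/N$ with a graded complement of $N$, and add the two pairs. The
resulting pair is admissible and $SN\subset N$. The map $\E S$ lies in the
space of odd graded maps $Y$ with $YW\subset N$ and $YN=0$. For such $Y$,
formula \eqref{chart} becomes $S_Y=S-Y+SYS$. The linear equation
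$Y-\E(SYS)=\E S$ is solvable in this space by \eqref{CS}.
\end{proof}

\begin{proposition}\label{exist}
An invertible system has a solution with $\varrho<1$, which depends
smoothly on $\Gamma$. If $Q_0$ is the projection onto $\Gamma\otimes\cH$
along $\Lambda(x)$, then $E(Q_0)$ is the projection onto $\Gamma$ along $V$.
\end{proposition}

\begin{proof}
Write $T$ for $T(x)$ and put $R=T^{-1}$. Let $\iota_j$ select the columns
of $T_j$. Put
$$
Q_j=T\iota_jR,\qquad\widehat Q_j=E_j(Q_j)=T\iota_jE_j(R),\qquad q_j=E(Q_j).
$$
For $i\ne j$, applying $\iota_iE_i$ to \eqref{fockid} gives
$\iota_iE_i(R)q_j=0$. Hence $\widehat Q_iq_j=0$ and $q_iq_j=0$. Since
$\sum_jq_j=1$, the $q_j$ are complementary idempotents, and
$\rank q_j=\Tr q_j=\rank\iota_j$. We also have $\widehat Q_jT_j=T_j$. It
follows that $\ran q_0=\Gamma$, and that for $j\ge1$ the matrix
$\widehat Q_j(t_j)$ is almost surely the projection onto $\ran T_j(t_j)$
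along $\ker q_j$. This projection is essentially bounded. By continuity,
$W=\ran T_j(t_j)\oplus\ker q_j$ for every $t_j\in K_j$.

For $j\ge1$ put $V_j=\ran q_j\subset W_j$, $\Omega_j=W_j\cap\ker q_j$ and
$A_j=\widehat Q_j-q_j$. The pair $(\bigoplus V_j,\bigoplus\Omega_j)$ is
admissible and smooth in $\Gamma$, and $\ker q_0=V$. Its map $S$ is given by
\begin{equation}\label{Sform}
Sv=A_j(t_j)v\quad(v\in V_j),\qquad
Sw=-\sum_{i\ne0,j}\ve_i\ve_jq_iw\quad(w\in\Omega_j).
\end{equation}
Thus $\E S=0$.

It remains to prove $\varrho<1$. Put $A=\sum_{j\ge1}A_j$. We have
$E(A_j)=0$, $A_jq_j=A_j$ and $q_jA_j=0$. The matrix
$1+A=\sum_{j\ge0}\widehat Q_j$ has the inverse
$\widetilde R=\sum_{j\ge0}q_jQ_j$, and $(1+A)q_j\widetilde R=Q_j$. Apply
Lemma~\ref{fock} to $1+A$, with $\iota_j=q_j$. It shows that the entries of
$\widetilde Rq_i$ lie in $\C\oplus\Pi_i\cH$. Now
$$
\widetilde R=1-\widetilde RA
=1-\sum_{j\ge1}\sum_{i\ne j}(\widetilde Rq_i)A_j ,
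$$
and in each term multiplication by $A_j$ lengthens a reduced word by one
letter. By induction, the part of $\widetilde R$ of word length $k$ is
$(-A)^k$. These parts are orthogonal, so $A^k\to0$ in $L^2$.

Let $v\in V_j$. By \eqref{Sform} and the orthogonality of distinct products
of signs,
\begin{align*}
\E\|S^{(2k-1)}\cdots S^{(1)}v\|^2
&=\sum\E\big\|A_{j_k}(t^{(k)}_{j_k})\cdots A_{j_1}(t^{(1)}_{j_1})v\big\|^2\\
&=\|A^k(v\otimes1)\|^2 .
\end{align*}
The sum runs over sequences with $j_1=j$ and distinct neighbours, and the
$t^{(i)}$ are independent copies of $t$. Since $S$ is bounded and sends
$\Omega$ into $V$, we obtain $\cG^k\to0$. Hence $\varrho<1$.
\end{proof}

By Lemma~\ref{uniq} and Proposition~\ref{exist}, a system which has a
solution of radius $1$ is not invertible.

\section{Solutions on the real axis}

We now attach a system to $z-P$ and solve it at an ordinary point.

Suppose that $W$ carries a nondegenerate graded Hermitian form
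$[\cdot,\cdot]$ with $\Lambda(t)^\perp=\Lambda(t)$ for $t\in K$. We call
the system \emph{Hermitian} if also $\Gamma^\perp=\Gamma$. For a solution,
let $h$ be the even form equal to $[\cdot,\cdot]$ on $\Omega$ and to
$-[\cdot,\cdot]$ on $V$. Whatever $\Gamma$ is, \eqref{sub} gives
\begin{equation}\label{ward}
(h-\cG h)(\xi,\xi)=
\begin{cases}0,&\xi\in V,\\ \E[\xi+S\xi,\xi+S\xi],&\xi\in\Omega .\end{cases}
\end{equation}
In a Hermitian system, therefore, $\cG h=h$.

In the notation of Lemma~\ref{lin}, define the system $\fS(z)$ by
$W_j=\C^l\oplus\C^l$ and
$$
T_jv=(v,a_jv),\qquad
\Gamma(z)=\Big\{((v,w_j))_{j=1}^n:\ \sum_jw_j=b(z)v\Big\}.
$$
The space $\Gamma(z)$ is the kernel of the surjection
$$
((v_j,w_j))_j\mapsto\Big(v_2-v_1,\dots,v_n-v_1,\ b(z)v_1-\sum_jw_j\Big).
$$
Hence elementary operations reduce the matrix of $\fS(z)$ to
$L(z)\oplus1$, and this matrix is stably associated to $z-P$. In
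particular, $\fS(z)$ is invertible for non-real $z$.

On each $W_j$ use the form $[(v,w),(v',w')]=-i(v'^*w-w'^*v)$. Then
$\Lambda(t)^\perp=\Lambda(t)$. For $1\le a\le r$ let $e_a\in W_1$ be the
vector with $v=0$ and with $w$ the $a$th unit vector. Define
$\theta:W\to\C^r$ by $\theta_a(\xi)=-i[\xi,e_a]$. Thus $\theta(\xi)$
consists of the first $r$ coordinates of $v_1$. For $\gamma\in\Gamma(z)$
and $\gamma'\in\Gamma(z')$ we have
\begin{equation}\label{green}
[\gamma,\gamma']=-i(z-\bar z')\,\theta(\gamma')^*\theta(\gamma).
\end{equation}
So $\Gamma(z)^\perp=\Gamma(\bar z)$, and $\fS(\lambda)$ is Hermitian for
real $\lambda$. Moreover,
\begin{equation}\label{shift}
\Gamma(z)=\Big\{\gamma+(z-\lambda)\sum_a\theta_a(\gamma)e_a:\
\gamma\in\Gamma(\lambda)\Big\}.
\end{equation}

Given a solution of $\fS(z)$, let $m\ge0$ be the even graded form which
vanishes on $V$ and satisfies $m(\xi,\xi)=\E\|\theta((1+S^0)\ve\xi)\|^2$ on
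$\Omega$. Write $e_a=\gamma_a+y_a$ with $\gamma_a\in\Gamma(z)$ and
$y_a\in V$, and put
$$
g=\frac1r\sum_{a=1}^r\theta_a(\gamma_a).
$$
From \eqref{ward}, \eqref{green} and the expansion of
$[e_a-\gamma_a,e_a-\gamma_a]$ we get
\begin{gather}
h-\cG h=2(\Im z)\,m,\label{ward1}\\
-2\Im g=\frac1r\sum_a\big(h(y_a,y_a)+2(\Im z)\|\theta(\gamma_a)\|^2\big).
\label{ward2}
\end{gather}

\begin{lemma}\label{phys}
Let $(V,\Omega)$ be a solution of $\fS(z)$.
\begin{enumerate}
\item[(a)] If $\Im z>0$ and $\varrho<1$, then $g=G_\mu(z)$.
\item[(b)] The pair $(V^\perp,\Omega^\perp)$ is a solution of
$\fS(\bar z)$. It has the same radius, and its value of $g$ is the complex
conjugate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{uniq} the solution is that of Proposition~\ref{exist}.
Hence $\gamma_a=E(Q_0)e_a$. Write $Q_0(e_a\otimes1)=((v,w_j))_j$. This
vector differs from $e_a\otimes1$ by an element of $\Lambda(x)$. Summing
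the second components shows that $L(z)(x)v$ is the $a$th unit vector. Now
apply Lemma~\ref{lin}.

(b) Let $S^\dagger$ be the adjoint of $S$ for $[\cdot,\cdot]$. It is odd
for the new pair, and
$$
(1-S^\dagger)V^\perp=\Lambda(t)^\perp,\qquad
(1-S^\dagger)\Omega^\perp=(\ve\Gamma(z))^\perp .
$$
So the new pair is a solution with map $-S^\dagger$ and the same radius. If
$e_a=\gamma_a'+y_a'$ is the new decomposition, then
$0=[y_a,y_a']=-i\theta_a(\gamma_a)+i\overline{\theta_a(\gamma_a')}$.
\end{proof}

A nonzero system is \emph{stable} if $\delta(N)<0$ for all graded
$N\ne0,W$. The next lemma contains the algebraic part of the argument.

\begin{lemma}\label{core}
Let $\lambda$ be ordinary. Then $\fS(\lambda)$ has subsystems $N_1$ and
$N_0=N_1\cap N_1^\perp$ such that $N_0$ and $W/N_1$ are invertible and
$N_1/N_0$ is a stable Hermitian system.
\end{lemma}

\begin{proof}
By Proposition~\ref{cohn}, the matrix $T$ of $\fS(\lambda)$ is full and has
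the same irreducible factors as $\lambda-P$. By \eqref{tri}, fullness gives
$\delta(N)\le0$ for all graded $N$.

We claim that $\delta(N)=0$ makes $N$ a subsystem. Otherwise some
$T_j''(t_j)$ with $t_j\in K_j$ is not injective modulo $N$. After a
constant column operation, a column of $T''$ is then divisible by
$X_j-t_j$. By Lemma~\ref{lin1} this is an irreducible factor of $T$, and
$x_j-t_j$ is not invertible. This is impossible at an ordinary point.

Since $\delta(N\cap N')+\delta(N+N')\ge\delta(N)+\delta(N')$, the
intersection of two subsystems is a subsystem. Only one irreducible factor
of $T$ fails to be invertible at $x$. Hence for each subsystem $N$, either
$N$ or $W/N$ is invertible.

In any Hermitian system a dimension count shows that $N^\perp$ is a
subsystem whenever $N$ is. The form puts $N^\perp$ and $W/N$ in duality,
and the two distinguished subspaces of $N^\perp\otimes\cH$ are the
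annihilators of those of $(W/N)\otimes\cH$. Two closed subspaces are
complementary exactly when their annihilators are. So $N^\perp$ is
invertible if and only if $W/N$ is.

Let $N_1$ be a minimal non-invertible subsystem of $\fS(\lambda)$. Then
$W/N_1$ is invertible, hence so are $N_1^\perp$ and its subsystem $N_0$.
Therefore $C=N_1/N_0$ is not invertible. The induced form on $C$ is
nondegenerate. The two distinguished subspaces of $C$ are isotropic and
their dimensions add up to $\dim C$. So $C$ is Hermitian.

Suppose that $N\ne0,C$ is a graded subspace of $C$ with $\delta(N)\ge0$.
Its preimage in $N_1$ has the same value of $\delta$. The preimage is
therefore a subsystem, and it is invertible by minimality. So $N$ is an
invertible subsystem of $C$. The same argument applies to
$N^\perp\subset C$, so $C/N$ is invertible too. Then $C$ is invertible, a
contradiction.
\end{proof}

The a priori bound in the next proof uses a functional of the kind
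introduced by Kempf and Ness \cite{KN}. Its lower estimate follows the
argument for simple Brascamp--Lieb data in \cite{BCCT}. For semicircular
elements, Mai and Speicher \cite{MS} found a relation between such a
functional and the Fuglede--Kadison determinant.

\begin{lemma}\label{compact}
A stable Hermitian system has a solution with $\varrho\le1$.
\end{lemma}

\begin{proof}
Put $d=\dim W$. Fix a graded inner product such that
$[\xi,\xi']=\langle J\xi,\xi'\rangle$ with $J=J^*=J^{-1}$.

\emph{Perturbation.} For $s>0$ replace $T_0$ by $e^{sJ}T_0$. For
$\gamma\in\Gamma$ we have
$[e^{sJ}\gamma,e^{sJ}\gamma]=\sinh(2s)\|\gamma\|^2$. The form is thus
uniformly positive on $e^{sJ}\Gamma\otimes\cH$, while it vanishes on
$\Lambda(x)$. So the angle between these two spaces is positive. The matrix
$T^s(x)$ of the perturbed system is therefore bounded below, hence
invertible. Let $(V_s,\Omega_s)$ be the solution from
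Proposition~\ref{exist}, with map $S_s$ and form $h_s$.

By \eqref{ward}, $h_s-\cG h_s$ is positive semidefinite, and definite on
$\Omega_s$. Since the radius is less than $1$, the Neumann series shows the
same for $h_s$. The kernel $N$ of $h_s$ is a graded subspace of $V_s$ on
which $\cG h_s$ vanishes. Hence $S_sN=0$, so $N\subset\Lambda(t)$ and
$\delta(N)\ge0$. Stability gives $N=0$. Thus $h_s$ is an inner product, and
in this inner product
\begin{equation}\label{contr}
\E S_s^*S_s\le1 .
\end{equation}
Regard $h_s$ as a matrix for the fixed inner product and put
$$
\Phi(s)=\frac12\sum_{j=0}^n\E\log\det\big((T_j^s)^*h_sT_j^s\big)
-\frac12\log\det h_s .
$$

\emph{Upper bound for $\Phi$.} For an admissible pair with basis matrices
$\mathbf v,\mathbf w$, put
\begin{align*}
\beta={}&\E\log|\det(T_1(t_1),\dots,T_n(t_n),\mathbf w)|\\
&+\log|\det(\mathbf v,e^{sJ}T_0)|-\log|\det(\mathbf v,\mathbf w)| .
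\end{align*}
This does not depend on the bases. Applying $1+Y$ to the pair, with $Y$ odd
and graded, changes $\beta$ by $-\Re\Tr(Y\,\E S)+O(\|Y\|^2)$. So solutions
are critical points of $\beta$.

Let $\beta(s)$ be the value at $(V_s,\Omega_s)$. Then
$\beta'(s)=\Re\Tr(Jq_0)$, where $q_0$ is the projection onto $e^{sJ}\Gamma$
along $V_s$. By \eqref{FK} and Proposition~\ref{exist}, this is also the
derivative of $(\Tr\otimes\tau)\log|T^s(x)|$. The latter function is
bounded above on $(0,1]$, and hence so is $\beta(s)$. Computing in
$h_s$-orthonormal bases of $V_s$ and $\Omega_s$ and using \eqref{contr}, we
obtain
\begin{equation}\label{upper}
\Phi(s)=\beta(s)+\tfrac12\E\log\det(1+S_s^*S_s)\le\beta(s)+d/2\le c
\qquad(0<s\le1).
\end{equation}

\emph{Lower bound for $\Phi$.} Let $\pi$ be a graded orthogonal projection
of rank $k$, where $0<k<d$. By stability, almost surely
$$
\sum_{j=0}^n\rank(\pi T_j)=k-\delta(\ker\pi)\ge k+1 .
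$$
Let $\nu_j(\pi)$ be the number of singular values of $\pi T_j^s$ greater
than $c_0$. We use monotone convergence as $c_0\downarrow0$, the Lipschitz
continuity of singular values, and the compactness of the set of such
$\pi$. They give $c_0,s_0>0$ such that $\sum_j\E\nu_j(\pi)\ge k+1/2$ for
all these $\pi$ and all $s\le s_0$. We may also assume that
$\sum_j\nu_j(1)=d$ for all $t$ and $s\le s_0$.

Let $\sigma_1^2\ge\dots\ge\sigma_d^2$ be the eigenvalues of $h_s$. Choose
orthonormal eigenvectors, each lying in some $W_j$, and let $\pi_k$ project
onto the first $k$ of them. Since $h_s\ge\sigma_k^2\pi_k$, the matrix
$(T_j^s)^*h_sT_j^s$ has at least $\nu_j(\pi_k)$ eigenvalues above
$c_0^2\sigma_k^2$. The numbers $\nu_j(\pi_k)$ are nondecreasing in $k$.
With $n_k=\sum_j\E\nu_j(\pi_k)$ and $n_0=0$, we get
\begin{align*}
\Phi(s)&\ge d\log c_0+\sum_{k=1}^d(n_k-n_{k-1}-1)\log\sigma_k\\
&=d\log c_0+\sum_{k=1}^{d-1}(n_k-k)\log\frac{\sigma_k}{\sigma_{k+1}}
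\ge d\log c_0+\frac12\log\frac{\sigma_1}{\sigma_d}.
\end{align*}
By \eqref{upper}, $\sigma_1/\sigma_d$ stays bounded as $s\to0$.

\emph{Passage to the limit.} The projection $\kappa_s$ onto $V_s$ along
$\Omega_s$ is $h_s$-orthogonal. So $\|\kappa_s\|$ and, by \eqref{contr},
$\E\|S_s\|^2$ are bounded in the fixed norm. Along a sequence $s\to0$ we
have $\kappa_s\to\kappa$. Put $V=\ran\kappa$ and $\Omega=\ker\kappa$. The
maps $S_s^0$ are bounded, because $\ve=1$ has positive probability. Hence
$\Gamma\cap V=0$.

Suppose that $T_j(t_0)v\in\Omega$ for some $j\ge1$, $t_0\in K_j$ and
$v\ne0$. Then $\|\kappa T_j(t_j)v\|\le c|t_j-t_0|$ on $K_j$. Since
$T_j(t_j)v=(1+S_s)\kappa_sT_j(t_j)v$, we have
$$
\liminf_s\,(1+\|S_s\|)\ge c'|t_j-t_0|^{-1},\qquad c'>0 .
$$
By Fatou's lemma this contradicts \eqref{reg}. So $(V,\Omega)$ is
admissible and $S_s\to S$ uniformly. Hence $\E S=0$ and $\varrho\le1$.
\end{proof}

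The next proof adapts an equality-case argument from the theory of matrix
product states \cite{PG}.

\begin{lemma}\label{rigid}
Consider a solution of radius $1$ of a stable Hermitian system. Then $1$ is
an algebraically simple eigenvalue of $\cG$. If $h\ne0$, then $1-\cB$ is
invertible.
\end{lemma}

\begin{proof}
If a projection $q$ satisfies $\cG(q)\le cq$, its kernel is invariant. By
stability and \eqref{inv}, the only invariant subspaces are $0$ and $W$.
So Proposition~\ref{PF} gives the first claim.

Let $h\ne0$. Since $\cG h=h$, the form $h$ is definite. Use $\pm h$ as the
inner product, so that $\E S^*S=1$. Proposition~\ref{PF} also gives a
graded operator $D>0$, preserving $V$ and $\Omega$, with $\E SD^2S^*=D^2$.
Put $\widetilde S=D^{-1}SD$, so that $\E\widetilde S\widetilde S^*=1$.

Suppose that $\cB Y=Y\ne0$. Put $Z=D^{-1}Y$ and normalize it so that
$\|Z\|=1$. Then $Z=\E(\widetilde SZS)$. For $\xi\in N=\ker(1-Z^*Z)$,
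$$
\|\xi\|^2=\E\langle ZS\xi,\widetilde S^*Z\xi\rangle
\le(\E\|ZS\xi\|^2)^{1/2}(\E\|\widetilde S^*Z\xi\|^2)^{1/2}\le\|\xi\|^2 .
$$
Equality forces $S\xi\in N$ and $ZS\xi=\widetilde S^*Z\xi$ almost surely.
As $Z^*Z$ is graded and preserves $V$ and $\Omega$, the space $N$ is
invariant. Hence $N=W$, and the odd map $A=D^{-2}Y$ satisfies $AS=S^*A$.

Let $\eta=1$ on $\Omega$ and $\eta=-1$ on $V$. The nonzero graded form
$\psi(\xi,\xi')=\langle A\eta\xi,\xi'\rangle$ vanishes on $V$ and on
$\Omega$. If $\xi,\xi'$ both lie in $V$, or both in $\Omega$, then
$$
\psi(\xi+S\xi,\xi'+S\xi')
=\pm\big(\langle A\xi,S\xi'\rangle-\langle AS\xi,\xi'\rangle\big)=0 .
$$
So $\psi$ vanishes on $\Lambda(t)$ and on $\Gamma$. Write
$\psi(\xi,\xi')=[B\xi,\xi']$. The map $B$ is graded. It preserves
$\Lambda(t)$ and $\Gamma$, because the system is Hermitian. If $c$ is an
eigenvalue of $B$, the rank-nullity theorem on $\Lambda(t)$, $\Gamma$ and
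$W$ gives
$$
\delta(\ker(B-c))+\delta(\ran(B-c))\ge0 .
$$
By stability $B=c$, and $c\ne0$. Then $[\cdot,\cdot]$ vanishes on $V$ and
$\Omega$, contrary to $h\ne0$.
\end{proof}

We return to the polynomial.

\begin{proposition}\label{real}
Let $\lambda$ be ordinary. Then $\fS(\lambda)$ has a solution with
$\varrho\le1$. Every solution with $\varrho=1$ has the following
properties.
\begin{enumerate}
\item[(a)] The eigenvalue $1$ of $\cG$ is algebraically simple. We denote
by $\varphi_0$ and $\ell_0$ a nonnegative eigenvector and a positive
eigenfunctional with $\ell_0(\varphi_0)=1$.
\item[(b)] If $h\ne0$, then $1-\cB$ is invertible.
\item[(c)] $\ell_0(m)>0$ and $\sum_a\varphi_0(y_a,y_a)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N_0,N_1$ from Lemma~\ref{core} and put $C=N_1/N_0$. The systems $N_0$
and $W/N_1$ have solutions of radius less than $1$ by
Proposition~\ref{exist}. The system $C$ has one of radius at most $1$ by
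Lemma~\ref{compact}. Two applications of Lemma~\ref{lift} give a solution
of $\fS(\lambda)$ with $\varrho\le1$.

Now take any solution with $\varrho=1$. Apply Lemma~\ref{uniq} to the maps
$N_0\to W$ and $W\to W/N_1$. It shows that $N_0$ and $N_1$ are invariant,
and that the induced solutions of $N_0$ and $W/N_1$ have radius less than
$1$. The induced solution of $C$ therefore has radius $1$. By \eqref{CS},
all diagonal blocks of $\cG$ and $\cB$ have spectral radius less than $1$,
except the block of the pair $(C,C)$. So (a) follows from
Lemma~\ref{rigid}.

For the same reason, $\cG$ has spectral radius less than $1$ on the forms
which vanish on $N_1\times N_1$. If $h=\cG h\ne0$, then $h$ is not among
these forms. So the corresponding form on $C$ is nonzero, and
Lemma~\ref{rigid} gives (b).

To prove (c), write $\ell_0(\varphi)=\sum_k\varphi(\xi_k,\xi_k)$, where
each $\xi_k$ lies in some $V\cap W_j$ or $\Omega\cap W_j$. Let $N$ be the
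span of the $\xi_k$. Applying $\ell_0\cG=\ell_0$ to a nonnegative form with
kernel $N$ shows that $N$ is invariant. The solution induced on $N$ has
radius $1$, so $N$ is not invertible. Suppose that $\ell_0(m)=0$. Then
$\theta$ vanishes on $N\cap\Gamma(\lambda)$ by \eqref{inv}, and
\eqref{shift} gives $N\cap\Gamma(\lambda)\subset\Gamma(i)$. Since $\fS(i)$
is invertible, the matrix of $N$ is bounded below at $x$, hence invertible.
This is a contradiction.

Similarly, $N'=\ker\varphi_0$ is invariant. The solution induced on $W/N'$
has radius $1$, so $W/N'$ is not invertible. Suppose that all $y_a$ lie in
$N'$. Then all $e_a$ lie in $\Gamma(\lambda)+N'$, and \eqref{shift} gives
$\Gamma(i)\subset\Gamma(\lambda)+N'$. The matrix of $W/N'$ is then
surjective at $x$, which is again a contradiction.
\end{proof}

\section{Local behaviour of the density}

We are ready to prove the results of Section~2. The reduction to one scalar
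equation along a Perron--Frobenius eigenvector follows the pattern of
\cite{AjEK,AEK}. We bound the order of that equation by uniqueness, without
computing its coefficients.

\medskip
{\bf Proof of Theorem~\ref{main}.}
Fix a solution $(V,\Omega)$ of $\fS(\lambda)$ with $\varrho\le1$. For $z$
near $\lambda$ the pair remains admissible for $\fS(z)$. Let $S_z$ be its
odd map. By \eqref{chart}, the nearby solutions of the systems $\fS(z)$ are
the zeros of the holomorphic function
$$
F(z,Y)=\E\big((1-S_zY)^{-1}(S_z-Y)\big),\qquad
\partial_YF(\lambda,0)=\cB-1 .
$$
The quantity $g$ is holomorphic in $(z,Y)$. We transport the forms and the
map $\cG$ of a nearby solution to $(V,\Omega)$ by means of $1+Y$.

Suppose first that $\varrho<1$. By \eqref{CS} and the implicit function
theorem there is a holomorphic family of solutions of radius less than $1$
for $z$ near $\lambda$. By Lemma~\ref{phys}(a), $g$ continues $G_\mu$
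across the real axis. For real $z$, \eqref{ward1} gives $h=0$, and
\eqref{ward2} gives $\Im g=0$. Then $\lambda\notin\supp\mu$, which is
false. Hence $\varrho=1$.

By Propositions~\ref{PF} and \ref{real}(a), the radius of a nearby solution
is the simple eigenvalue of its map $\cG$ close to $1$. Let $\ell$ be the
eigenfunctional with $\ell(\varphi_0)=1$. It varies smoothly and is real on
Hermitian forms. Applying it to \eqref{ward1} and using
Proposition~\ref{real}(c), we get for all nearby solutions
\begin{equation}\label{key}
(1-\varrho)\,\ell(h)=2(\Im z)\,\ell(m),\qquad\ell(m)>0 .
\end{equation}
At the fixed solution $h=c\varphi_0$ with real $c$. We distinguish two
cases.

\emph{Case $1$: $c\ne0$.} By \eqref{ward2} and Proposition~\ref{real}(c),
$\Im g$ is nonzero and its sign is opposite to that of $c$. Passing to
$(V^\perp,\Omega^\perp)$ if necessary, we may assume by Lemma~\ref{phys}(b)
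that $\Im g<0$ and $c>0$. Proposition~\ref{real}(b) gives a holomorphic
family of solutions for $z$ near $\lambda$, and $\ell(h)>0$ on this family.
For $\Im z>0$, \eqref{key} gives $\varrho<1$, so $g=G_\mu(z)$. Thus $G_\mu$
continues holomorphically to $\lambda$, with $\Im G_\mu(\lambda)<0$. By
Stieltjes inversion we obtain (a).

\emph{Case $2$: $c=0$.} Now $V$ and $\Omega$ are complementary isotropic
subspaces, so $V^\perp=V$ and $\Omega^\perp=\Omega$. The isotropy of
$\Lambda(t)$ and $\ve\Gamma(\lambda)$ gives $[S\xi,\xi']=-[\xi,S\xi']$.
With $\eta$ as in Lemma~\ref{rigid}, put
$$
\varphi_Y(\xi,\xi')=[Y\eta\xi,\xi'] .
$$
The map $Y\mapsto\varphi_Y$ is a linear bijection from odd graded maps to
even graded forms, and $\varphi_{\cB Y}=\cG\varphi_Y$. For
$\xi,\xi'\in\Omega$, apply \eqref{green} to $\ve(\xi+S_z\xi)\in\Gamma(z)$
and $\ve(\xi'+S\xi')\in\Gamma(\lambda)$. Differentiating at $z=\lambda$ and
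taking expectations, we obtain
$$
\varphi_{\partial_zF(\lambda,0)}=-im .
$$
The range of $\cG-1$ is $\ker\ell_0$, and $\ell_0(m)>0$. So the full
differential of $F$ at $(\lambda,0)$ is surjective. Its kernel is spanned
by $(0,Y_0)$, where $\varphi_{Y_0}=\varphi_0$. The nearby solutions
therefore form a smooth holomorphic curve
$$
z=\lambda+O(\alpha^2),\qquad Y=\alpha Y_0+O(\alpha^2),
$$
where $\alpha$ ranges over a small disc about $0$.

On this curve the transported form $h$ equals
$$
\varphi_Y(\xi,\xi')+\overline{\varphi_Y(\xi',\xi)}
=2(\Re\alpha)\,\varphi_0(\xi,\xi')+O(|\alpha|^2).
$$
By \eqref{ward2} and Proposition~\ref{real}(c), there is $c_1>0$ with
\begin{equation}\label{first}
-\Im g=c_1\Re\alpha+O(|\alpha|^2),\qquad
\ell(h)=2\Re\alpha+O(|\alpha|^2).
\end{equation}
Hence $g$ is a local coordinate on the curve, with a real value $g_0$ at
$\alpha=0$. Write $z=\Psi(g)$. Then $\Psi'(g_0)=0$.

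The involution in Lemma~\ref{phys}(b) fixes the base point. It therefore
preserves the curve, on which it acts by $g\mapsto\bar g$. So $\Psi$ is
real on the real axis, and for real $g$ the solution is fixed by the
involution, which means that $h=0$. The smooth function $\ell(h)$ thus
vanishes for real $g$. With \eqref{first} this gives
\begin{equation}\label{sign}
\ell(h)=-(\Im g)\big(2/c_1+o(1)\big),\qquad g\to g_0 .
\end{equation}

The function $\Psi$ is not constant. Otherwise, take a non-real $g$ near
$g_0$. By \eqref{key} and \eqref{sign}, it gives a solution of
$\fS(\lambda)$ with $\varrho=1$ and $h\ne0$. Such a solution is isolated by
Proposition~\ref{real}(b), whereas this one lies on a curve of solutions of
$\fS(\lambda)$.

Hence there is a holomorphic change of variable
$g=g(\zeta)=g_0+c_2\zeta+\cdots$, with real coefficients and $c_2>0$, such
that
$$
z-\lambda=\pm\zeta^k,\qquad k\ge2 .
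$$
If $\Im\zeta<0$ and $\Im z>0$, then $\varrho<1$ by \eqref{key} and
\eqref{sign}. Lemma~\ref{phys}(a) now shows that, for small $\zeta$,
\begin{equation}\label{inverse}
G_\mu(\lambda\pm\zeta^k)=g(\zeta)
\qquad\text{whenever }\Im\zeta<0\text{ and }\Im(\pm\zeta^k)>0 .
\end{equation}

The lower half-plane consists of $k$ sectors, which $\pm\zeta^k$ maps
alternately onto the upper and the lower half-plane. Since $g$ is injective
near $0$, \eqref{inverse} allows only one sector of the first kind.
Therefore either $k=2$, or $k=3$ and this sector is the middle one, which
means that the sign is $+$. In both cases \eqref{inverse} expresses $G_\mu$
on a half-disc as a convergent power series in $(z-\lambda)^{1/k}$. So
$\mu$ has the continuous density $p(u)=-\pi^{-1}\Im G_\mu(u+i0)$ near
$\lambda$.

For $k=2$, the boundary value of $\zeta$ is real on one side of $\lambda$
and equals $-i|u-\lambda|^{1/2}$ on the other. This gives (b). For $k=3$,
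it has modulus $|u-\lambda|^{1/3}$ and argument $-2\pi/3$ or $-\pi/3$. This
gives (c), with the constant $\sqrt3\,c_2/(2\pi)$.
$\square$

\medskip
{\bf Proof of Proposition~\ref{crit}.}
We have to show that $\lambda-P$ is not stably associated to any $X_j-t$
with $t\in K_j$. Suppose that it is.

In the unitary case, pass to commuting variables and take determinants. The
image of $\lambda-P$ is then $X_j-t$ times a nonzero monomial. It has two
exponent vectors, which differ by a unit vector. But the set of exponent
vectors of a self-adjoint Laurent polynomial is symmetric about the origin.
This is impossible.

In the self-adjoint case, substitute a tuple $B$ of complex $k\times k$
matrices. An invertible matrix over $\cA$ has a constant determinant at
$B$. Hence $\det(\lambda-P(B))=c_k\det(B_j-t)$ with $c_k\ne0$. By Amitsur's
theorem on generic matrices \cite[Chapter~3]{Ro}, the determinant of a
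nonzero noncommutative polynomial does not vanish identically on
$k\times k$ matrices for large $k$. Applied to the top homogeneous part of
$P$, this shows that the left side has degree $k\deg P$. So $\deg P=1$, and
the case $k=1$ gives $P=aX_j+b$, which was excluded.
$\square$

\medskip
{\bf Proof of Corollary~\ref{generic}.}
A factorization of $\lambda-P$ into nonconstant factors would factor the
top homogeneous part. By Proposition~\ref{crit}, all points of $\supp\mu$
are ordinary. Cover this compact set by finitely many of the neighbourhoods
given by Theorem~\ref{main}. The assertions about $\mu$ follow.

A homogeneous polynomial of degree $D$ is zero or reducible exactly when,
for some $0<k<D$, its coefficients form an $n^k\times n^{D-k}$ matrix of
rank at most one. This is an algebraic condition, and $X_1^D+X_2^D$ does
not satisfy it.
$\square$

\medskip
{\bf Proof of Corollary~\ref{moments}.}
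At the right endpoint of the support only case (b) of Theorem~\ref{main} is
possible. The part of $\mu$ outside a neighbourhood of $\lambda$
contributes $O(\lambda_1^k)$ with $\lambda_1<\lambda$. The substitution
$u=\lambda(1-v/k)$ in the remaining integral gives
$$
\int u^k\mu(du)\sim\tfrac12\sqrt\pi\,f(\lambda)\,\lambda^{k+3/2}k^{-3/2}.
\qquad\square
$$

\end{document}
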